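\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\Et}{\mathrm{Et}}
\newcommand{\RP}{\mathrm{RP}}
\newcommand{\RPS}{\mathrm{RPS}}
\newcommand{\FRP}{\mathrm{FRP}}
\newcommand{\uG}{\underline{\Gamma}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\into}{\hookrightarrow}
\newcommand{\isomto}{\overset{\sim}{\to}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
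\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation and Conventions}

\begin{document}

\title{Finiteness and duality for $p$-adic nearby cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a quasi-projective scheme over a complete discrete valuation ring of mixed characteristic $(0,p)$ whose residue field has a finite $p$-basis, and a constructible complex of $\Z/p^{n}\Z$-modules on its generic fiber. We show that each nearby cycle sheaf is a finite successive extension of smooth unipotent group schemes over closed subvarieties of the special fiber. We then show that the relatively perfect nearby cycle functor commutes with duality. No condition is imposed on the reduction or on the ramification of the coefficients. These are the $p$-torsion counterparts of theorems of Deligne and Gabber. The second solves a problem posed by Kato and Suzuki.
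\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aim of the paper}
Let $X$ be a scheme of finite type over a complete discrete valuation ring $\cO_{K}$ of mixed characteristic $(0,p)$, with generic fiber $j\colon U\into X$ and special fiber $i\colon Y\into X$. The \emph{nearby cycles} $i^{*}Rj_{*}F$ carry the cohomology of a constructible sheaf $F$ on $U$ to characteristic $p$. For $F$ of order prime to $p$, the theory of nearby cycles rests on two theorems valid for all $X$ and $F$: they are constructible (Deligne \cite{Del77}), and they commute with duality (Gabber \cite[Th\'eor\`eme 4.2]{Ill94}). We prove the counterparts of both theorems for $p$-power torsion.

Nearby cycles with $p$-torsion coefficients usually have infinite stalks, so finiteness has to be understood differently. For smooth $X$ and constant coefficients, Bloch and Kato \cite{BK86} found finite filtrations by sheaves of differential forms. Hyodo \cite{Hyo88} treated semistable $X$. For log smooth and regular schemes, see Saito--Sato \cite{SS18} and Bhatt--Mathew \cite{BM23}. All of these results concern Tate twists of constant sheaves on good models.

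Duality requires Kato's site of \emph{relatively perfect} $Y$-schemes \cite{Kat86,Kat87}. Kato and Suzuki \cite{KS19} constructed a nearby cycle functor $R\Psi$ in this setting and proved duality for Tate twists on smooth $X$. In their introduction they ask for an extension to non-smooth $X$ and to constructible coefficients. Related dualities were obtained by Sato \cite{Sat07} for semistable schemes and by Suzuki \cite{Suz21} for two-dimensional local rings. Arbitrary coefficients have been treated for $X=\Spec\cO_{K}$. In that case Bertapelle and Suzuki \cite[Theorem 1.2 (1)]{BS20} proved that the sheaves $R^{q}\Psi F$, which receive their cycle class maps when $q=1$, are relative perfections of algebraic groups, and Galet \cite[Section 4.2]{Gal25} proved duality.

We show that the case of $\Spec\cO_{K}$ implies the general case, provided that it is available for \emph{imperfect} residue fields. The reduction uses no alterations and no computations with symbols.

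\subsection{Main results}
Let $k$ be the residue field of $K$, and assume that $[k:k^{p}]=p^{r_{0}}$ is finite. Put $\Lambda=\Z/p^{n}\Z$. Let $X$ be any quasi-projective $\cO_{K}$-scheme.

A $Y$-scheme is relatively perfect if its relative Frobenius over $Y$ is invertible. Let $Y_{\FRP}$ be the \'etale site of flat relatively perfect $Y$-schemes. A small enough affine object $\Spec R$ has a unique complete flat lifting $h(R)$ over $X$. For $F\in D^{b}_{c}(U_{\et},\Lambda)$, the sheaf $R^{q}\Psi F$ on $Y_{\FRP}$ is associated with the presheaf
\[
R\mapsto H^{q}(h(R)[1/p],F).
\]
Its restriction to $Y_{\et}$ is the classical sheaf $i^{*}R^{q}j_{*}F$.

\begin{definition}\label{d.cons}
Let $Z\subseteq Y$ be an integral closed subscheme. Let $\mathcal{G}$ be the kernel of a smooth surjective homomorphism of $Z$-group schemes (not necessarily linear) between two vector bundles on $Z$. The sheaf $T\mapsto\mathcal{G}(T\times_{Y}Z)$ on $Y_{\FRP}$ is called \emph{elementary}. A sheaf of $\Lambda$-modules is \emph{RP-constructible} if it has a finite filtration with elementary graded pieces.
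\end{definition}

Such a $\mathcal{G}$ is a smooth affine group scheme over $Z$ with unipotent fibers.

\begin{theorem}\label{t.fin}
For every $F\in D^{b}_{c}(U_{\et},\Lambda)$, the sheaves $R^{q}\Psi F$ are RP-constructible, and almost all of them are zero.
\end{theorem}

We also show that RP-constructible sheaves form an abelian category which contains the coherent sheaves and is stable under projective higher direct images. For the classical sheaves, this has the following consequences.

\begin{corollary}\label{c.main}
Put $M^{q}=i^{*}R^{q}j_{*}F$, a sheaf on $Y_{\et}$.
\begin{enumerate}
\item $M^{q}$ has a finite filtration whose graded pieces are sheaves of sections of smooth unipotent group schemes over integral closed subschemes of $Y$.
\item There is a finite set $S\subseteq Y$ such that a local section of $M^{q}$ is zero whenever its germs at all geometric points over $S$ are zero.
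\item Let $X$ be projective. Then each $H^{a}(Y_{k^{\mathrm{sep}}},M^{q})$ is the group of $k^{\mathrm{sep}}$-points of a smooth unipotent algebraic group over $k$. If $k$ is finite, then each $H^{a}(Y,M^{q})$ is finite.
\end{enumerate}
\end{corollary}

To state the duality, fix a closed immersion $\iota\colon X\into P$ with $P$ smooth and quasi-projective of pure relative dimension $d$ over $\cO_{K}$. Put $r=r_{0}+d$, and let $\nu_{n}(r)=W_{n}\Omega^{r}_{\log}$ be Kato's dualizing sheaf on $(P_{k})_{\FRP}$. Set
\[
\omega_{U}=R\iota^{!}\Lambda(r+1)[2d],\qquad
\omega_{Y}=\iota^{*}R\uG_{Y}\,\nu_{n}(r)[d],
\]
where $\uG_{Y}$ is the subsheaf of sections supported on $Y$. Write $D_{U}=R\sHom(-,\omega_{U})$ on $U_{\et}$ and $D_{Y}=R\sHom(-,\omega_{Y})$ on $Y_{\FRP}$. Thus $D_{U}$ is Verdier duality twisted by $(r_{0}+1)$.

\begin{theorem}\label{t.dual}
There is a trace morphism $R\Psi\omega_{U}\to\omega_{Y}[-r_{0}-1]$ such that, for every $F\in D^{b}_{c}(U_{\et},\Lambda)$, the pairing
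\[
R\Psi(D_{U}F)\otimes^{L}R\Psi F\to R\Psi\omega_{U}\to\omega_{Y}[-r_{0}-1]
\]
is perfect. In particular, $R\Psi\circ D_{U}\cong D_{Y}\circ R\Psi[-r_{0}-1]$.
\end{theorem}

For $X=P$ the trace extends that of \cite{KS19}. Note that our site contains all flat relatively perfect schemes, whereas \cite{KS19} and \cite{BS20} evaluate $R\Psi$ only on relatively perfectly smooth ones.

The induction behind both theorems is the one introduced in \cite{Del77}. One reduces to $X=\PP^{d}_{\cO_{K}}$. Near a non-closed point of $Y$, one passes to a space of dimension $d-1$ over a valuation ring with residue field $k(x)$. This is why imperfect residue fields are needed even when $k$ is finite. The remaining defect is supported at closed points and is detected by global cohomology.

The difficulty is to make this work for sheaves with infinite stalks and nonlinear morphisms. The main new ingredient is an Artin--Rees property for such morphisms (Proposition \ref{p.AR}), which we deduce from formal gluing. It gives both the abelian category (Theorem \ref{t.abelian}) and a local-global criterion for finiteness (Proposition \ref{p.LG}).

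\subsection{Organization}
Section \ref{s.site} collects facts on $Y_{\FRP}$. Section \ref{s.adm} introduces admissible complexes and proves the Artin--Rees property. Section \ref{s.cons} treats RP-constructible sheaves, and Section \ref{s.LG} proves the local-global criterion. These four sections take place in characteristic $p$. Theorem \ref{t.fin} and Corollary \ref{c.main} are proved in Section \ref{s.fin}, and Theorem \ref{t.dual} in Section \ref{s.dual}.

\begin{notation}
A field $\kappa$ of characteristic $p$ is \emph{F-finite} if $[\kappa:\kappa^{p}]<\infty$. A \emph{variety} is a quasi-projective scheme, possibly non-reduced, over an F-finite field. Sheaves are sheaves of $\Lambda$-modules, and big sites are taken in a fixed universe. A \emph{thick} subcategory is a full triangulated subcategory closed under direct summands. A pairing is \emph{perfect} if both adjoint morphisms are invertible. We fix a uniformizer $\pi$ of $K$.
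\end{notation}

\section{Flat relatively perfect sites}\label{s.site}

Let $Y$ be a variety and $D(Y)$ the derived category of sheaves on $Y_{\FRP}$. The cohomology of an object $T$ of this site can be computed on $T_{\et}$. A coherent sheaf $M$ on $Y$ defines a sheaf $T\mapsto\Gamma(T,M_{T})$, again denoted by $M$. This construction is exact by flatness.

\begin{definition}
$D_{0}(Y)\subseteq D(Y)$ is the thick subcategory generated by the coherent sheaves. For a subset $\Phi\subseteq Y$ stable under specialization, $D_{0,\Phi}(Y)$ is the thick subcategory generated by the coherent sheaves with support in $\Phi$.
\end{definition}

Clearly $D_{0,\Phi}(Y)$ is the union of the $D_{0,Z}(Y)$ over closed subsets $Z\subseteq\Phi$. For a morphism $f\colon Y'\to Y$, put $(f_{*}G)(T)=G(T\times_{Y}Y')$. If $f$ is projective, then $Rf_{*}$ maps $D_{0}(Y')$ to $D_{0}(Y)$, by coherence of higher direct images and flat base change.

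We recall canonical liftings (\cite[Lemma 1]{Kat82}, \cite[Section 3]{BS20}). Let $A$ be a noetherian ring, $I$ an ideal containing $p$, and $R$ a flat relatively perfect $A/I$-algebra. There is a unique $I$-adically complete flat $A$-algebra $h(R)$ with reduction $R$. If $B$ is a flat $A$-algebra with $B/IB$ relatively perfect over $A/I$, then its completion is $h(B/IB)$, and
\begin{equation}\label{e.adj}
\Hom_{A}(B,h(R))=\Hom_{A/I}(B/IB,R).
\end{equation}
If $\Spec A$ is a variety, then $h(R)$ is relatively perfect over $A$. Indeed, the Frobenius of $A$ is finite, so the source of the relative Frobenius of $h(R)$ is complete \cite[Tag 0912]{Sta}. This relative Frobenius is thus a map of complete flat $A$-algebras which is bijective modulo $I$.

An affine scheme over a separated base is \emph{small} if it maps into an affine open of the base. Small affine objects form a basis of our sites, and $h(R)$ does not depend on the affine open chosen. The next statement should be compared with the treatment of singular varieties in \cite{Kat87}.

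\begin{proposition}\label{p.closed}
Let $\iota\colon Z\into Y$ be a closed immersion of varieties.
\begin{enumerate}
\item The functor $\iota_{*}$ is exact. It has an exact left adjoint $\iota^{*}$, where $\iota^{*}G$ is the sheafification of $R\mapsto G(h(R))$.
\item The functor $\iota_{*}\colon D(Z)\to D(Y)$ is fully faithful, and
\[
\iota_{*}R\sHom(A,B)=R\sHom(\iota_{*}A,\iota_{*}B).
\]
\item It restricts to an equivalence $D_{0}(Z)\isomto D_{0,Z}(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Exactness of $\iota_{*}$ is checked on small \'etale sites. The formula for $\iota^{*}$ follows from \eqref{e.adj}, also for sheaves of sets. It shows that $\iota^{*}$ preserves finite limits, so that $(\iota^{*},\iota_{*})$ is a morphism of topoi, and that $\iota^{*}\iota_{*}=\mathrm{id}$. This proves (1) and (2).

The essential image of $\iota_{*}$ consists of the objects $G$ with $G\isomto\iota_{*}\iota^{*}G$, so it is thick. A coherent sheaf supported on $Z$ has a finite filtration by $\cO_{Z}$-modules. This gives (3).
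\end{proof}

Over an F-finite field $\kappa$, call a sheaf \emph{algebraic} if it is the relative perfection $H_{0}^{\RP}$ of a smooth commutative $\kappa$-group $H_{0}$ of finite type. This is the sheaf $T\mapsto H_{0}(T)$. By \cite[Propositions 8.7 and 8.12]{BS20}, algebraic sheaves are closed under kernels, cokernels and extensions. The morphism $H_{0}^{\RP}\to H_{0}$ is faithfully flat \cite[Proposition 8.13]{BS20}. Hence a power of $p$ that kills the sheaf also kills $H_{0}$. In particular $H_{0}$ is affine and unipotent.

\begin{proposition}\label{p.field}
\begin{enumerate}
\item An algebraic sheaf killed by $p$ is the kernel of a smooth surjective homomorphism $\varphi\colon\Ga^{m}\to\Ga^{l}$ over $\kappa$.
\item $D_{0}(\kappa)$ consists of the bounded complexes with algebraic cohomology sheaves.
\item Let $g\colon\Spec\kappa'\to\Spec\kappa$ be a finite extension and $G\in D^{+}(\kappa')$. If $Rg_{*}G$ is zero (respectively, lies in $D_{0}(\kappa)$), then $G$ is zero (respectively, lies in $D_{0}(\kappa')$).
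\end{enumerate}
\end{proposition}

\begin{proof}
(1) The group $H_{0}$ embeds in a vector group \cite[Lemma B.1.10]{CGP15}, and a quotient of a vector group is a vector group \cite[Chapter IV, Section 3, No.\ 6]{DG70}. The quotient map is smooth because $H_{0}$ is.

(2) A smooth surjection is an epimorphism of \'etale sheaves. So by (1) and the filtration by the kernels of the powers of $p$, algebraic sheaves lie in $D_{0}(\kappa)$. Conversely, the bounded complexes with algebraic cohomology form a thick subcategory containing $\Ga$.

(3) We may treat separable and purely inseparable extensions separately. In the separable case, $G$ is a direct summand of $g^{*}g_{*}G$, and $g^{*}\Ga=\Ga$. In the purely inseparable case there is a map $\kappa'\to\kappa$ such that both composites with $\kappa\to\kappa'$ are powers of Frobenius. On relatively perfect schemes, base change by Frobenius is isomorphic to the identity. Hence $g$ induces an equivalence of sites. This equivalence matches the two categories $D_{0}$, since $g_{*}\Ga\cong\Ga^{[\kappa':\kappa]}$.
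\end{proof}

\section{Admissible complexes}\label{s.adm}

Let $Y$ be a variety. For a closed subset $Z\subseteq Y$, write $H^{q}_{Z}(T,G)$ for cohomology with support in the inverse image of $Z$.

\begin{definition}\label{d.adm}
An object $G\in D^{+}(Y)$ is \emph{admissible} if the following hold for quasi-compact separated objects of $Y_{\FRP}$ and all $q$.
\begin{enumerate}
\item[(A1)] The functor $H^{q}(-,G)$ takes filtered inverse limits with affine transition morphisms to direct limits.
\item[(A2)] If an affine morphism $T'\to T$ is an isomorphism over a closed subscheme $Z\subseteq Y$, then $H^{q}_{Z}(T,G)\isomto H^{q}_{Z}(T',G)$.
\end{enumerate}
The thick subcategory of admissible objects is denoted by $\cD$.
\end{definition}

By Mayer--Vietoris, both conditions can be checked on small affine objects. In (A2), flatness implies that $T'\to T$ is an isomorphism over every infinitesimal neighborhood of $Z$. Since local cohomology commutes with flat base change, coherent sheaves are admissible. Thus $D_{0}(Y)\subseteq\cD$.

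For $\Phi\subseteq Y$ stable under specialization, put $\uG_{\Phi}=\varinjlim_{Z\subseteq\Phi}\uG_{Z}$, where $Z$ runs over closed subsets. We say that $G\in D^{+}(Y)$ is \emph{supported in $\Phi$} if $R\uG_{\Phi}G\isomto G$. The admissible objects supported in $\Phi$ form a thick subcategory $\cD_{\Phi}$ containing $D_{0,\Phi}(Y)$. Cohomology of quasi-compact separated schemes commutes with filtered direct limits of sheaves. It follows that $R\uG_{\Phi}R\uG_{\Phi'}=R\uG_{\Phi\cap\Phi'}$ and that $R\uG_{\Phi}$ maps $\cD$ to $\cD_{\Phi}$.

A \emph{pro-open} subscheme $u\colon Y'\to Y$ is the intersection of a filtered family of affine opens. It is an object of $Y_{\FRP}$, and $u^{*}$ is restriction to this object. Put $\Phi=Y\setminus Y'$. For $G\in\cD$, the localization triangles and (A1) give a distinguished triangle
\begin{equation}\label{e.loc}
R\uG_{\Phi}G\to G\to Ru_{*}u^{*}G.
\end{equation}
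Hence the kernel of $u^{*}$ on $\cD$ is $\cD_{\Phi}$. By adjunction, $u^{*}$ is fully faithful on the Verdier quotient $\cD/\cD_{\Phi}$.

\begin{lemma}\label{l.supp}
Let $\iota\colon Z\into Y$ be a closed immersion and $G\in\cD_{Z}$. Then $G\isomto\iota_{*}\iota^{*}G$.
\end{lemma}

\begin{proof}
Let $\Spec B$ be a small affine object and $I$ the ideal of $Z$. By (A2), we have $H^{q}(B,G)\isomto H^{q}(h(B/IB),G)$. Now sheafify and use Proposition \ref{p.closed} (1).
\end{proof}

Fix a locally closed immersion of $Y$ into a projective space. A \emph{form} is a homogeneous polynomial $s$ of positive degree, and $V(s)$ is its zero scheme in $Y$. The following is the Artin--Rees property.

\begin{proposition}\label{p.AR}
Let $A\in D_{0}(Y)$.
\begin{enumerate}
\item $\Hom(A,-)$ commutes with filtered direct limits of uniformly bounded below complexes of sheaves.
\item Let $s$ be a form of degree $e$, let $G\in\cD_{V(s)}$, and let $M$ be a bounded complex of coherent sheaves. Then
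\[
\varinjlim_{c}\Hom_{D(Y)}(M(-ce),G)=0,
\]
where the transition maps are induced by multiplication by $s$.
\item Every morphism from $A$ to an object of $\cD_{\Phi}$ factors through an object of $D_{0,\Phi}(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Pushforward by a closed immersion preserves admissibility, supports and filtered direct limits. By Proposition \ref{p.closed}, we may therefore assume that $Y$ is open in a projective space. It is then enough to prove (1) and (2), for $\Ext$ groups of all degrees, when $A$ and $M$ are vector bundles. The sheaf attached to a vector bundle is represented by the relative perfection of its total space \cite[Section 2]{BS20}. This is an object of $Y_{\FRP}$ which is affine over $Y$.

For any commutative group object $W$ of $Y_{\FRP}$, the Breen--Deligne resolution \cite[Theorem 4.5]{Sch19} gives a spectral sequence
\begin{equation}\label{e.BD}
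E_{1}^{ab}=\bigoplus_{\lambda}H^{b}(W^{m_{a,\lambda}},G)\Longrightarrow\Ext_{\Z}^{a+b}(W,G),
\end{equation}
functorial in $W$ and $G$. The sums are finite, and the integers $m_{a,\lambda}$ do not depend on $W$. If $W$ is a $\Lambda$-module, the triangle $W[1]\to W\otimes^{L}_{\Z}\Lambda\to W$ gives a functorial long exact sequence
\[
\cdots\to\Ext^{q-2}_{\Lambda}(W,G)\to\Ext^{q}_{\Lambda}(W,G)\to\Ext^{q}_{\Z}(W,G)\to\cdots.
\]
By induction on $q$, it suffices to prove (1) and (2) for $\Ext_{\Z}$. Then (1) follows from \eqref{e.BD}.

(2) Let $W_{c}$ represent $M(-ce)$, and put $W_{\infty}=\varprojlim_{c}W_{c}\in Y_{\FRP}$. Let $\Spec R$ be a small affine object of $V(s)_{\FRP}$, with canonical lifting $h(R)$ over $Y$. By \eqref{e.adj},
\[
W_{\infty}(R)=W_{\infty}(h(R))=\varprojlim_{c}\bigl(M(-ce)\otimes h(R)\bigr).
\]
This limit is zero, because $h(R)$ is $s$-adically separated. So the zero section $Y\to W_{\infty}^{m}$ is an isomorphism over $V(s)$ for each $m$. As $G$ is supported in $V(s)$, conditions (A1) and (A2) give
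\[
\varinjlim_{c}H^{b}(W_{c}^{m},G)\isomto H^{b}(W_{\infty}^{m},G)\isomto H^{b}(Y,G).
\]
Comparing \eqref{e.BD} for the $W_{c}$ with \eqref{e.BD} for the zero group proves (2).

(3) The objects $A$ satisfying (3) are closed under shifts and direct summands. They are also closed under extensions. To see this, let $A'\to A\to A''$ be a triangle whose outer terms satisfy (3), and let $A\to G$ be a morphism with $G\in\cD_{\Phi}$. Factor $A'\to G$ through $B'\in D_{0,\Phi}(Y)$, and let $G'\in\cD_{\Phi}$ be the cone of $B'\to G$. Then $A\to G'$ factors through $A''$, and hence through some $B''\in D_{0,\Phi}(Y)$. Let $G''$ be the cone of $B''\to G'$. The morphism $A\to G$ factors through the fiber of $G\to G''$, which is an extension of $B''$ by $B'$.

So we may take $A=M$ coherent. By (1), we may replace $G$ by $R\uG_{Z}G$ for a closed subset $Z=V(s_{1})\cap\dots\cap V(s_{t})$ of $\Phi$. By (2), the morphism $M\to G$ factors through the cone $M_{1}$ of $s_{1}^{c}\colon M(-c\deg s_{1})\to M$ for large $c$. This is a bounded complex of coherent sheaves with cohomology supported in $V(s_{1})$. Apply the same argument to $M_{1}\to G$ and $s_{2}$, and so on. We reach a complex $M_{t}\in D_{0,Z}(Y)$.
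\end{proof}

\begin{corollary}\label{c.frac}
\begin{enumerate}
\item $D_{0}(Y)\cap\cD_{\Phi}=D_{0,\Phi}(Y)$.
\item Let $A\in D_{0}(Y)$ and $G\in\cD$. Every morphism $A\to G$ in $\cD/\cD_{\Phi}$ is represented by a diagram $A\leftarrow A'\to G$ in $\cD$, where $A'\in D_{0}(Y)$ and the cone of $A'\to A$ lies in $D_{0,\Phi}(Y)$.
\item The objects of $\cD/\cD_{\Phi}$ isomorphic to objects of $D_{0}(Y)$ form a full triangulated subcategory.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Proposition \ref{p.AR} (3) to the identity. For (2), start with any representative $A\leftarrow B\to G$, and let $E\in\cD_{\Phi}$ be the cone of $B\to A$. Factor $A\to E$ through $E_{0}\in D_{0,\Phi}(Y)$. The fiber $A'$ of $A\to E_{0}$ then maps to $B$ over $A$. Statement (3) follows from (2).
\end{proof}

\section{RP-constructible sheaves}\label{s.cons}

We now extend Proposition \ref{p.field} (2), and with it \cite[Proposition 8.12]{BS20} for unipotent groups, from fields to varieties.

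\begin{theorem}\label{t.abelian}
Let $Y$ be a variety. A complex lies in $D_{0}(Y)$ if and only if it is bounded and its cohomology sheaves are RP-constructible. Consequently, RP-constructible sheaves include the coherent sheaves and are closed under kernels, cokernels, extensions and higher direct images by projective morphisms.
\end{theorem}

\begin{proof}
An elementary sheaf is the kernel of an epimorphism between two coherent sheaves on $Y_{\FRP}$, so it lies in $D_{0}(Y)$. This proves the ``if'' part, and the last sentence follows formally from the first.

Let $A\in D_{0}(Y)$. It is bounded. We show by noetherian induction on $Y$ that its cohomology sheaves are RP-constructible. By Proposition \ref{p.closed}, we may assume that $Y$ is reduced. Let $u\colon\eta=\Spec\kappa\to Y$ be a generic point, $Z$ its reduced closure, and $\Phi=Y\setminus\{\eta\}$.

We use a second induction, on $\sum_{q}n_{q}$, where $p^{n_{q}}$ is the exponent of the sheaf $\mathcal{H}^{q}(u^{*}A)$. If $u^{*}A=0$, then $A\in D_{0,\Phi}(Y)$ by \eqref{e.loc} and Corollary \ref{c.frac} (1). So $A$ comes from a proper closed subscheme, and the noetherian induction applies.

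Otherwise, let $q$ be minimal with $\mathcal{H}^{q}(u^{*}A)\neq0$, and let $H$ be the kernel of $p$ on this sheaf. There is a natural morphism $H[-q]\to u^{*}A$. By Proposition \ref{p.field}, the sheaf $H$ is the kernel of a smooth surjection
\[
\varphi\colon\Ga^{m}\to\Ga^{l},\qquad
\varphi(x)=\varphi_{0}x+\sum_{e\ge1}\varphi_{e}x^{(p^{e})}.
\]
Here the $\varphi_{e}$ are matrices over $\kappa$, and $x^{(p^{e})}$ is the coordinatewise power. After a linear change of coordinates, $\varphi_{0}$ is the projection to the first $l$ coordinates.

We first extend $H$ over $Z$. For a form $s$ not vanishing at $\eta$, let $\cI_{s}\subseteq\cO_{Z}$ be the invertible ideal that it defines. Choose such a form $s_{0}$ so that $\varphi$ has regular coefficients and is surjective over $Z\setminus V(s_{0})$. After replacing $s_{0}$ by a power, we have $a\cI_{s_{0}}\subseteq\sqrt{\cI_{s_{0}}}$ for every entry $a$ of every $\varphi_{e}$ with $e\ge1$.

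Let $s$ be a multiple of $s_{0}$ not vanishing at $\eta$. Then $\varphi$ extends to a homomorphism $\cI_{s}^{\oplus m}\to\cI_{s}^{\oplus l}$ of vector group schemes over $Z$. In terms of a local generator $t$ of $\cI_{s}$, it is
\[
x\mapsto\varphi_{0}x+\sum_{e\ge1}t^{p^{e}-1}\varphi_{e}x^{(p^{e})}.
\]
This homomorphism is smooth, and it equals $\varphi_{0}$ on the fibers over $V(s)$. So it is surjective, and its kernel defines an elementary sheaf $G_{s}$ with $u^{*}G_{s}=H$. If $s$ divides $s'$, then $G_{s'}\subseteq G_{s}$.

Next we extend the morphism $H[-q]\to u^{*}A$. By \eqref{e.loc}, the obstruction to extending it to $G_{s_{0}}[-q]\to A$ is a morphism $G_{s_{0}}[-q]\to R\uG_{\Phi}A[1]$. By Proposition \ref{p.AR} (1), it factors through $E=R\uG_{V(s)}A[1]$ for some $s$ as above. Apply Proposition \ref{p.AR} (2) to the last two terms of the exact sequences
\[
0\to G_{s^{c}}\to\cI_{s^{c}}^{\oplus m}\to\cI_{s^{c}}^{\oplus l}\to0.
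\]
We get $\varinjlim_{c}\Hom(G_{s^{c}}[-q],E)=0$. Thus for $G=G_{s^{c}}$ with $c$ large, there is an extension $G[-q]\to A$. Let $A'\in D_{0}(Y)$ be its cone.

The map $G\to\mathcal{H}^{q}(A)$ is injective over $\eta$. By flatness, a section of $G\subseteq\cO_{Z}^{\oplus m}$ that vanishes over $\eta$ is zero. So this map is injective. Hence $\mathcal{H}^{a}(A)=\mathcal{H}^{a}(A')$ for $a\ne q$, and the sequence
\[
0\to G\to\mathcal{H}^{q}(A)\to\mathcal{H}^{q}(A')\to0
\]
is exact. In passing from $A$ to $A'$, the number $n_{q}$ drops by one and the others are unchanged. The second induction applies to $A'$ and completes the proof.
\end{proof}

\section{A local-global criterion}\label{s.LG}

In this section, $k$ is F-finite, $Y=\PP^{d}_{k}$, and $f\colon Y\to\Spec k$ is the structure morphism. For each standard chart $\A^{d}_{k}$ and each coordinate $x$ on it, take the generic fiber $\A^{d-1}_{k(x)}$ of $x\colon\A^{d}_{k}\to\A^{1}_{k}$. List these pro-open subschemes as $Y_{1},\dots,Y_{t}$, and put $\Phi_{a}=Y\setminus Y_{a}$. Then $\Phi=\bigcap_{a}\Phi_{a}$ is the set of closed points of $Y$.

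\begin{lemma}\label{l.punct}
Let $E\in\cD$ satisfy $E|_{Y_{a}}=0$ for all $a$. If $Rf_{*}E$ is zero (respectively, lies in $D_{0}(k)$), then $E$ is zero (respectively, lies in $D_{0}(Y)$).
\end{lemma}

\begin{proof}
By \eqref{e.loc}, the object $E$ is supported in each $\Phi_{a}$, hence in $\Phi$. By Lemma \ref{l.supp},
\[
E\cong\bigoplus_{y\in\Phi}R\uG_{y}E\cong\bigoplus_{y\in\Phi}\iota_{y*}E_{y}
\]
with $E_{y}\in D^{+}(k(y))$. So $Rf_{*}E\cong\bigoplus_{y}Rg_{y*}E_{y}$, where $g_{y}\colon\Spec k(y)\to\Spec k$. If this object lies in $D_{0}(k)$, then so does each summand. Moreover almost all summands vanish, by Proposition \ref{p.AR} (1) applied to the identity. Both assertions now follow from Proposition \ref{p.field} (3).
\end{proof}

\begin{proposition}\label{p.LG}
Let $G\in\cD$. Assume that $G|_{Y_{a}}\in D_{0}(Y_{a})$ for all $a$ and that $Rf_{*}G\in D_{0}(k)$. Then $G\in D_{0}(Y)$.
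\end{proposition}

\begin{proof}
Recall that $\cD/\cD_{\Phi_{a}}\to D(Y_{a})$ is fully faithful. Every coherent sheaf on $Y_{a}$ extends to $Y$. So by Corollary \ref{c.frac} (3), every object of $D_{0}(Y_{a})$ is a direct summand of the restriction of an object of $D_{0}(Y)$.

Put $G_{0}=G$. By the previous paragraph and Corollary \ref{c.frac} (2), we can successively choose triangles
\[
A_{a}\to G_{a-1}\to G_{a}\qquad(1\le a\le t)
\]
with $A_{a}\in D_{0}(Y)$ and with the first arrow a split epimorphism over $Y_{a}$. Note that each $G_{a}$ again satisfies the assumptions on $G$. The second arrow is zero over $Y_{a}$, so by \eqref{e.loc} it factors through $R\uG_{\Phi_{a}}G_{a}$. By functoriality, the composite $G\to G_{t}$ factors as
\[
G\to R\uG_{\Phi_{1}}G_{1}\to R\uG_{\Phi_{1}}R\uG_{\Phi_{2}}G_{2}\to\dots\to R\uG_{\Phi}G_{t}\to G_{t}.
\]
It is therefore zero in $\cD/\cD_{\Phi}$. Its fiber $A$ lies in $D_{0}(Y)$, so in $\cD/\cD_{\Phi}$ we have $A\cong G\oplus G'$ for some $G'$.

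We now use Thomason's device \cite{TT90} for extending perfect complexes. The cone of the projector $A\to A$ onto $G'$ is $G\oplus G[1]$. By Corollary \ref{c.frac} (3), this object is isomorphic in $\cD/\cD_{\Phi}$ to an object of $D_{0}(Y)$. By Corollary \ref{c.frac} (2), there is then a triangle
\[
A'\to G\oplus G[1]\to E
\]
in $\cD$ with $A'\in D_{0}(Y)$ and $E\in\cD_{\Phi}$. Both $Rf_{*}A'$ and $Rf_{*}G$ lie in $D_{0}(k)$, and hence so does $Rf_{*}E$. Lemma \ref{l.punct} gives $E\in D_{0}(Y)$. Therefore $G\in D_{0}(Y)$.
\end{proof}

\section{Finiteness of nearby cycles}\label{s.fin}

Let $X$ be a quasi-projective $\cO_{K}$-scheme with fibers $U$ and $Y$. From now on $h$ denotes canonical lifting along $Y\into X$, and a subscript $K$ means that $p$ is inverted.

For a sheaf $F$ on the big \'etale site $U_{\Et}$, let $\Psi F$ be the sheaf on $Y_{\FRP}$ associated with the presheaf $R\mapsto F(h(R)_{K})$ on small affine objects. The functor $\Psi$ is the inclusion of sheaves into presheaves, followed by two inverse image functors of topoi. Its derived functor $R\Psi$ therefore has cup products. We apply it to complexes on $U_{\et}$ by pulling them back to $U_{\Et}$.

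For smooth $X$, let $Y_{\RPS}$ be the site of $Y$-schemes that are Zariski locally relative perfections of smooth $Y$-schemes. The restriction of our $R\Psi$ to $Y_{\RPS}$ is the functor of \cite[Corollary 3.3]{KS19}. In this case all relatively perfect $Y$-schemes are flat \cite[Proposition 5.2]{Kat86}, and \cite[Proposition 2.2]{KS19} gives
\begin{equation}\label{e.RPS}
R\sHom(A,G)|_{Y_{\RPS}}\isomto R\sHom(A|_{Y_{\RPS}},G|_{Y_{\RPS}})
\end{equation}
for $A\in D_{0}(Y)$ and $G\in D^{+}(Y)$. In particular, restriction to $Y_{\RPS}$ is bijective on $\Hom(A,G)$.

\begin{proposition}\label{p.psi}
Let $F\in D^{b}_{c}(U_{\et},\Lambda)$.
\begin{enumerate}
\item Let $\tilde{T}$ be a flat $X$-scheme whose special fiber $T$ is relatively perfect over $Y$. Then $R\Psi F|_{T_{\et}}$ is the classical complex $i^{*}Rj_{*}F$ formed on $\tilde{T}$. If $\tilde{T}=\Spec B$ is henselian along $\pi$, then $R\Gamma(T,R\Psi F)=R\Gamma(B_{K},F)$.
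\item $R\Psi F$ is admissible.
\item For a projective morphism $f\colon X\to X_{1}$, we have $R\Psi Rf_{*}F\isomto Rf_{*}R\Psi F$, compatibly with cup products.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For a small affine $\Spec B$ \'etale over $\tilde{T}$, the completion of $B$ is $h(B/\pi B)$. This defines a morphism from the classical complex to $R\Psi F|_{T_{\et}}$. By the Fujiwara--Gabber theorem \cite[Corollary 1.18 (2)]{BM21}, the generic fibers of the henselization and of the completion of $B$ along $\pi$ have the same cohomology with torsion coefficients. So the morphism is invertible on stalks. The last assertion follows from the affine analogue of proper base change \cite{Gab94}.

(2) Let $R=\varinjlim R_{\lambda}$. Then $\varinjlim h(R_{\lambda})$ is a flat lifting of $R$ which is henselian along $\pi$. So (1) implies (A1).

For (A2), let $R\to R'$ be an isomorphism over $Z\subseteq Y$. Let $J$ be the ideal of $Z$ in $X$. By flatness, $h(R)\to h(R')$ is bijective modulo every power of $J$. Consider the triangle $j_{!}F\to Rj_{*}F\to i_{*}i^{*}Rj_{*}F$ on $\Spec h(R)$. Its middle term has no cohomology with support in $V(J)$. Hence
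\[
H^{q}_{Z}(\Spec R,R\Psi F)=H^{q+1}_{V(J)}(\Spec h(R),j_{!}F),
\]
and likewise for $R'$. The complex $j_{!}F$ is pulled back from $X$. The two right-hand sides agree by formal gluing for \'etale cohomology \cite[Theorems 5.4 and 6.4]{BM21}. This is the statement that cohomology with torsion coefficients and support in $V(J)$ is unchanged by a ring map which is bijective modulo all powers of the finitely generated ideal $J$.

(3) Functoriality of $h$ gives a transformation $\Psi f_{*}\to f_{*}\Psi$ compatible with products. Let $\Spec R$ be a small affine object over the special fiber of $X_{1}$. Apply (1) to $\Spec h(R)$ and to $X\times_{X_{1}}\Spec h(R)$. The assertion on $(\Spec R)_{\et}$ becomes the proper base change theorem.
\end{proof}

By uniqueness of canonical liftings, $R\Psi$ commutes with \'etale localization on $X$. We also need another localization. Let $X=\PP^{d}_{\cO_{K}}$, and let $Y_{a}=\A^{d-1}_{k(x)}$ be as in Section \ref{s.LG}. Let $\cO_{K_{a}}$ be the completion of $\cO_{K}[x]_{(\pi)}$, whose residue field $k(x)$ is F-finite. Then $X_{a}=\A^{d-1}_{\cO_{K_{a}}}$ is flat over $X$ with special fiber $Y_{a}$. Canonical liftings over $X_{a}$ and over $X$ coincide. Writing $U_{a}$ for the generic fiber of $X_{a}$, we obtain
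\begin{equation}\label{e.gen}
(R\Psi F)|_{Y_{a}}=R\Psi(F|_{U_{a}}),
\end{equation}
where the right-hand side is formed over $\cO_{K_{a}}$.

The induction starts from the theorem of Bertapelle and Suzuki, which we have to extend from $(\Spec k)_{\RPS}$ to all relatively perfect $k$-schemes.

\begin{proposition}\label{p.point}
If $X=\Spec\cO_{K}$ and $F\in D^{b}_{c}(K_{\et},\Lambda)$, then $R\Psi F\in D_{0}(k)$.
\end{proposition}

\begin{proof}
We may assume that $F$ is a finite Galois module. Let $E$ be a functor from relatively perfect $k$-algebras to complexes. Say that $E$ \emph{respects resolutions} if, for each simplicial resolution $R_{\bullet}\to R$ by relatively perfect algebras, the direct sum total complex of $E(R_{\bullet})$ maps quasi-isomorphically to $E(R)$. This property passes to cones and direct summands. It holds for $R\mapsto R$, hence for $R\mapsto R\Gamma(R,A)$ with $A\in D_{0}(k)$.

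We claim that it also holds for $R\mapsto R\Gamma(R,R\Psi F)=R\Gamma(h(R)_{K},F)$. Let $C$ be the completion of an algebraic closure $\bar{K}$. Let $C^{\flat}$ be its tilt, and choose $p^{\flat}$ with $\cO_{C^{\flat}}/p^{\flat}=\cO_{C}/p$. Choose a coefficient field $k\to\cO_{K}/p$, so that $h(R)/p=R\otimes_{k}\cO_{K}/p$. Since $k$ is formally smooth over $\F_{p}$, the map $k\to\cO_{C}/p$ lifts to $\cO_{C^{\flat}}$.

Let $S^{\flat}$ be the $p^{\flat}$-adic completion of $R\otimes_{k}\cO_{C^{\flat}}$. It is a flat $\cO_{C^{\flat}}$-algebra, and it is perfect because $R$ is relatively perfect. Its untilt $S$ is a complete flat $\cO_{C}$-algebra lifting $R\otimes_{k}\cO_{C}/p$. By uniqueness of such liftings modulo each power of $p$ \cite[Lemma 1]{Kat82}, the ring $S$ is the completion of $h(R)\otimes_{\cO_{K}}\cO_{\bar{K}}$. The latter ring is henselian along $p$. Functorially in $R$, we get
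\begin{align*}
R\Gamma(h(R)\otimes_{\cO_{K}}\bar{K},\F_{p})
&\cong R\Gamma(S[1/p],\F_{p})\cong R\Gamma(S^{\flat}[1/p^{\flat}],\F_{p})\\
&\cong\bigl[R\otimes_{k}Q\xrightarrow{\mathrm{Frob}-1}R\otimes_{k}Q\bigr],
\end{align*}
where $Q=C^{\flat}/p^{\flat}\cO_{C^{\flat}}$ and the last complex is in degrees $0$ and $1$. The first isomorphism is Fujiwara--Gabber. The second is the invariance of \'etale cohomology under tilting \cite[Theorem 2.2.7]{CS24}. The third is Artin--Schreier theory, together with the bijectivity of $\mathrm{Frob}-1$ on $p^{\flat}S^{\flat}$.

The last complex respects resolutions. By d\'evissage, $R\Gamma(h(R)\otimes\bar{K},F)$ also respects resolutions and lies in degrees $0$ and $1$. The field $K$ has finite $p$-cohomological dimension \cite{Kat82}. So $R\Gamma(\Gal(\bar{K}/K),-)$ is computed by a finite complex of exact functors commuting with direct sums. This proves the claim, and shows that $R\Psi F$ is bounded.

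By \cite[Propositions 9.6 and 8.7]{BS20}, the restriction of each $R^{q}\Psi F$ to $(\Spec k)_{\RPS}$ is the restriction of an algebraic sheaf. By Proposition \ref{p.field} (2) and \eqref{e.RPS}, there are therefore an object $A\in D_{0}(k)$ and a morphism $A\to R\Psi F$ that is invertible on $(\Spec k)_{\RPS}$. Let $G$ be its cone.

We have $R\Gamma(R,G)=0$ when $R$ is the relative perfection of a polynomial ring in finitely many variables. By (A1), the same holds for any set of variables. These rings are the free relatively perfect $k$-algebras, so every relatively perfect algebra has a simplicial resolution by them, namely the cotriple resolution. Since $R\Gamma(-,G)$ respects resolutions, $G=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.fin}]
By Theorem \ref{t.abelian}, it suffices to show that $R\Psi F\in D_{0}(Y)$.

First take $X=\PP^{d}_{\cO_{K}}$, with structure morphism $f$. We use induction on $d$, for all $K$ and $F$ at once. The case $d=0$ is Proposition \ref{p.point}. The assertion for a projective space implies the assertion for its open subschemes, by extension by zero and restriction. So \eqref{e.gen} and the induction hypothesis give $(R\Psi F)|_{Y_{a}}\in D_{0}(Y_{a})$ for all $a$. The complex $Rf_{*}F$ is bounded and constructible, so
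\[
Rf_{*}R\Psi F\cong R\Psi Rf_{*}F\in D_{0}(k)
\]
by Propositions \ref{p.psi} (3) and \ref{p.point}. As $R\Psi F$ is admissible, Proposition \ref{p.LG} applies.

In general, choose a closed immersion $\iota\colon X\into P$ with $P$ open in a projective space. Then $\iota_{*}R\Psi F=R\Psi\iota_{*}F$ lies in $D_{0}(P_{k})$ and is supported in $Y$. We conclude by Corollary \ref{c.frac} (1) and Proposition \ref{p.closed}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.main}]
Statement (1) follows from Theorem \ref{t.fin} and Proposition \ref{p.psi} (1) with $\tilde{T}=X$. For (2), let $S$ consist of the generic points of the subschemes $Z$ occurring in the filtration. Each graded piece embeds in a vector bundle on the corresponding $Z$. So it has the required property, and this property passes to extensions.

For (3), let $f\colon Y\to\Spec k$ be the structure morphism. The sheaf $R^{q}\Psi F$ lies in $D_{0}(Y)$, so $R^{a}f_{*}R^{q}\Psi F$ is algebraic. Its geometric stalk is $H^{a}(Y_{k^{\mathrm{sep}}},M^{q})$. If $k$ is finite, coherent sheaves on $Y$ have finite cohomology groups, and hence so do all objects of $D_{0}(Y)$.
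\end{proof}

\section{Duality for nearby cycles}\label{s.dual}

Until the last proof, $X$ is smooth and quasi-projective of pure relative dimension $d$, and $r=r_{0}+d$. Put
\[
A^{\vee}=R\sHom(A,\nu_{n}(r)),\qquad F^{*}=R\sHom(F,\Lambda(r+1)),
\]
on $Y_{\FRP}$ and on $U_{\et}$ respectively.

We use the following results of Kato \cite[Sections 3 and 4]{Kat86}; see also \cite[Section 2]{KS19}. The sheaf $\nu_{n}(r)$ lies in $D_{0}(Y)$, and $A\mapsto A^{\vee}$ preserves $D_{0}(Y)$ with $A\isomto A^{\vee\vee}$. The sheaf $\nu_{n}(r)$ is flat over $\Lambda$, and its $p$-torsion is $\nu(r):=\nu_{1}(r)$. For $n=1$ there is an exact sequence
\[
0\to\nu(r)\to\Omega^{r}_{Y}\xrightarrow{C-1}\Omega^{r}_{Y}\to0,
\]
where the differentials are absolute and $C$ is the Cartier operator. Let $\delta\colon\Omega^{r}_{Y}\to\nu(r)[1]$ be its boundary. For a vector bundle $M$, evaluation followed by $\delta$ is a perfect pairing between $M$ and $\sHom_{\cO_{Y}}(M,\Omega^{r}_{Y})$.

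The next lemma is a special case of the relative duality of \cite{Kat86}. We include the short proof.

\begin{lemma}\label{l.Pd}
Let $n=1$ and $f\colon Y=\PP^{d}_{k}\to\Spec k$. There is an isomorphism $Rf_{*}\nu(r)\cong\nu(r_{0})[-d]$. With cup product it induces $Rf_{*}(A^{\vee})\isomto(Rf_{*}A)^{\vee}[-d]$ for all $A\in D_{0}(Y)$.
\end{lemma}

\begin{proof}
Multiplication by the \v{C}ech class of $d\log x_{1}\wedge\dots\wedge d\log x_{d}$ gives an isomorphism $\Omega_{k}^{r_{0}}[-d]\isomto Rf_{*}\Omega^{r}_{Y}$, which commutes with $C$. This gives the first assertion, compatibly with $\delta$ up to sign. For the second, we may take $A=\cO_{Y}(c)$, since these sheaves generate $D_{0}(Y)$. The pairing is then Serre duality followed by $\delta$ over $k$. It is perfect by Kato's result for vector bundles on $\Spec k$.
\end{proof}

Kato and Suzuki \cite[Theorem 3.4]{KS19} construct a trace morphism
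\[
\Tr\colon R\Psi\Lambda(r+1)\to\nu_{n}(r)[-r-1]
\]
on $Y_{\RPS}$. By Theorem \ref{t.fin} and \eqref{e.RPS}, it extends uniquely to $Y_{\FRP}$. With cup product it defines a morphism in $D_{0}(Y)$,
\begin{equation}\label{e.theta}
\theta_{F}\colon R\Psi(F^{*})\to(R\Psi F)^{\vee}[-r-1].
\end{equation}
Their theorem says that $\theta_{F}$ is invertible on $Y_{\RPS}$ when $F$ is a Tate twist of $\Lambda$. By \eqref{e.RPS}, it is then invertible on $Y_{\FRP}$.

Suppose that $n=1$ and that $Y$ is connected. Taking $F=\F_{p}(r+1)$, we find
\begin{equation}\label{e.unique}
\Hom\bigl(R\Psi\F_{p}(r+1),\nu(r)[-r-1]\bigr)\cong H^{0}(Y,R\Psi\F_{p})=\F_{p}.
\end{equation}
So every nonzero element of this group is a unit multiple of $\Tr$. This observation and its variants will replace all computations of traces.

\begin{proposition}\label{p.smooth}
The morphism $\theta_{F}$ is invertible for all $F\in D^{b}_{c}(U_{\et},\Lambda)$.
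\end{proposition}

\begin{proof}
\emph{Step 1: reduction to $n=1$.} By d\'evissage, we may assume that $F$ is a sheaf killed by $p$. We have $R\sHom_{\Lambda}(\F_{p},\Lambda)=\F_{p}$ and $R\sHom_{\Lambda}(\F_{p},\nu_{n}(r))=\nu(r)$. By adjunction, both duals in \eqref{e.theta} can be formed over $\F_{p}$. The traces are compatible with the inclusions $\F_{p}\into\Lambda$ and $\nu(r)\into\nu_{n}(r)$ by \cite[Proposition 5.2]{KS19}. So we may assume that $\Lambda=\F_{p}$.

\emph{Step 2: $X=\Spec\cO_{K}$.} This case is also in \cite[Section 4.2]{Gal25}. We use the Sylow argument of \cite[Proposition 9.6]{BS20}. Let $F$ be a finite Galois module. Choose an extension $g\colon\Spec L\to\Spec K$ of degree prime to $p$ such that $g^{*}F$ is a successive extension of copies of $\F_{p}$. Since $F$ is a direct summand of $g_{*}g^{*}F$, we may assume that $F=g_{*}\F_{p}$. Then $F^{*}=g_{*}\F_{p}(r_{0}+1)$.

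The residue extension $\bar{g}$ has degree prime to $p$, so it is \'etale. Uniqueness of canonical liftings gives $R\Psi g_{*}=\bar{g}_{*}R\Psi_{L}$, where $R\Psi_{L}$ is formed over $\cO_{L}$. The functor $\bar{g}_{*}$ commutes with duality. Hence the theorem of Kato and Suzuki over $L$ gives a morphism
\[
t_{1}\colon R\Psi(F^{*})\to\nu(r_{0})[-r_{0}-1]
\]
whose composite with the product $R\Psi(F^{*})\otimes^{L}R\Psi F\to R\Psi(F^{*})$ is perfect. In particular, the group of all morphisms with the same source and target as $t_{1}$ is $H^{0}(L,\F_{p})=\F_{p}$.

The pairing defining $\theta_{F}$ is the same product followed by $t_{2}=\Tr\circ R\Psi(\mathrm{tr}_{L/K})$. The trace $\mathrm{tr}_{L/K}\colon F^{*}\to\F_{p}(r_{0}+1)$ is a split epimorphism, so $t_{2}\ne0$. Thus $t_{2}$ is a unit multiple of $t_{1}$, and $\theta_{F}$ is invertible.

\emph{Step 3: $X=\PP^{d}_{\cO_{K}}$.} We use induction on $d$, for all $K$ at once. Let $E\in D_{0}(Y)$ be the cone of $\theta_{F}$.

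We first show that $E|_{Y_{a}}=0$. The integer $r$ is the same for $X_{a}/\cO_{K_{a}}$ as for $X/\cO_{K}$. The morphism $U_{a}\to U$ is a filtered limit of smooth morphisms, so $F^{*}|_{U_{a}}=(F|_{U_{a}})^{*}$. The restriction of $\Tr$ to $Y_{a}$ still gives a perfect pairing for Tate twists, so it is nonzero. By \eqref{e.unique}, it is a unit multiple of the trace of $X_{a}$. By \eqref{e.gen}, the restriction of $\theta_{F}$ to $Y_{a}$ is therefore a unit multiple of $\theta_{F|_{U_{a}}}$. This is invertible by induction, as $X_{a}$ is open in $\PP^{d-1}_{\cO_{K_{a}}}$.

By Lemma \ref{l.punct}, it remains to show that $Rf_{*}E=0$. Put
\[
N=Rf_{*}R\Psi\F_{p}(r+1)=R\Psi Rf_{*}\F_{p}(r+1).
\]
There are two morphisms
\[
t_{1},t_{2}\colon N\to\nu(r_{0})[-r_{0}-1-2d].
\]
The first is $Rf_{*}(\Tr)$ followed by the isomorphism of Lemma \ref{l.Pd}. The second is $R\Psi$ of the \'etale trace $Rf_{*}\F_{p}(r+1)\to\F_{p}(r_{0}+1)[-2d]$, followed by the trace of $\Spec\cO_{K}$. Consider the cup product
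\[
\mu_{F}\colon Rf_{*}R\Psi(F^{*})\otimes^{L}Rf_{*}R\Psi F\to N.
\]
By Lemma \ref{l.Pd}, we have $Rf_{*}E=0$ if and only if $t_{1}\mu_{F}$ is perfect. On the other hand, $t_{2}\mu_{F}$ is perfect for every $F$. This follows from Poincar\'e duality on $\PP^{d}_{K}$, Proposition \ref{p.psi} (3), and Step 2 applied to $Rf_{*}F$.

Now take $F=\F_{p}(r+1)$. For this $F$ both pairings are perfect, the first by the theorem of Kato and Suzuki. Hence $t_{1}$ and $t_{2}$ are nonzero elements of
\[
\Hom\bigl(N,\nu(r_{0})[-r_{0}-1-2d]\bigr)\cong H^{0}(Y,R\Psi\F_{p})=\F_{p}.
\]
They differ by a unit. So $t_{1}\mu_{F}$ is perfect for every $F$.

\emph{Step 4: general smooth $X$.} The assertion is Zariski local. We may assume that $X$ is affine, that $Y$ is connected, and that there is an \'etale morphism $e\colon X\to\PP^{d}_{\cO_{K}}$. The diagonal of $e$ is open and closed, so $F$ is a direct summand of $e^{*}e_{!}F$. As in Step 3, \eqref{e.unique} shows that $\theta_{e^{*}e_{!}F}$ is a unit multiple of the restriction of $\theta_{e_{!}F}$. The latter is invertible by Step 3.
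\end{proof}

\begin{proof}[Proof of Theorem \ref{t.dual}]
Let $\iota\colon X\into P$ be as in the introduction. The operations $(-)^{\vee}$ and $(-)^{*}$ now refer to $P$. Since $\nu_{n}(r)$ is admissible, Lemma \ref{l.supp} gives $\iota_{*}\omega_{Y}=R\uG_{Y}\nu_{n}(r)[d]$. By Proposition \ref{p.closed} (2),
\begin{equation}\label{e.DY}
\iota_{*}D_{Y}A=R\sHom(\iota_{*}A,R\uG_{Y}\nu_{n}(r))[d]=(\iota_{*}A)^{\vee}[d].
\end{equation}
On the generic fiber we have $\iota_{*}D_{U}F=(\iota_{*}F)^{*}[2d]$. Consider the composite
\[
\iota_{*}R\Psi\omega_{U}=R\Psi\iota_{*}\omega_{U}\to R\Psi\Lambda(r+1)[2d]\xrightarrow{\Tr}\nu_{n}(r)[2d-r-1].
\]
Since $2d-r-1=d-r_{0}-1$, it corresponds under \eqref{e.DY} to a morphism $R\Psi\omega_{U}\to\omega_{Y}[-r_{0}-1]$. We take this as the trace.

By construction and Proposition \ref{p.psi} (3), the functor $\iota_{*}$ carries the resulting morphism
\[
R\Psi(D_{U}F)\to D_{Y}(R\Psi F)[-r_{0}-1]
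\]
to $\theta_{\iota_{*}F}[2d]$. This is invertible by Proposition \ref{p.smooth}, and $\iota_{*}$ is fully faithful. So one adjoint of the pairing is invertible. For the other, replace $F$ by $D_{U}F$ and use the biduality $F\isomto D_{U}D_{U}F$ of \cite{Del77}.
\end{proof}

\end{document}
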